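\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\Lip{\mathrm{Lip}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Exponential inviscid damping and the $k^{-3}$ spectrum for 2D Euler and Navier--Stokes equations near an Ornstein--Uhlenbeck flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random body force on the four lowest modes of the torus makes an Ornstein--Uhlenbeck flow an exact solution of the 2D Euler and Navier--Stokes equations. For every intensity and correlation time, we prove that small bounded perturbations of its vorticity are, with high probability, damped exponentially fast modulo these four modes. The rate and the stability threshold do not depend on the viscosity. When finitely many other modes are stirred with logarithmically small amplitude, we prove the Kraichnan--Batchelor $k^{-3}$ law, with matching upper and lower bounds on every dyadic shell of the inertial range.
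\end{abstract}

\section{Introduction}

On $\T^2=\R^2/(2\pi\Z)^2$, with normalized Lebesgue measure, we study the Euler ($\kappa=0$) and Navier--Stokes ($\kappa>0$) equations with a body force:
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t\omega+v\cdot\nabla\omega=\kappa\Delta\omega-\mu\Pi\omega+f,\\
&v=\nabla^\perp G\omega .
\end{aligned}\right.
\end{equation}
The vorticity $\omega$ has zero mean, $G=(-\Delta)^{-1}$, $\nabla^\perp=(\partial_2,-\partial_1)$, and $\Pi$ is the orthogonal projection onto
$$\cE=\mathrm{span}\{\cos x_1,\sin x_1,\cos x_2,\sin x_2\}.$$
The coefficient $\mu\ge0$ is an optional drag on these four modes only. Given $\nu,\alpha>0$ and a standard Brownian motion $W$ in $\cE$, we set
\begin{equation}\label{OU}
dh=-\alpha h\,dt+\alpha\sqrt\nu\,dW,\qquad b=\nabla^\perp h,\qquad f=\partial_th+(\kappa+\mu)h .
\end{equation}
Then $\omega=h$ solves \eqref{NS}, and its velocity is the Ornstein--Uhlenbeck flow $b$. For $\mu=0$ we have the unmodified equations. For $\mu=\alpha-\kappa$ the force is the white noise $\alpha\sqrt\nu\,\dot W$. The perturbation $\xi=\omega-h$, $u=v-b$ satisfies, pathwise,
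\begin{equation}\label{pert}
\partial_t\xi+u\cdot\nabla\xi+b\cdot\nabla\xi+u\cdot\nabla h=\kappa\Delta\xi-\mu\Pi\xi .
\end{equation}

If $\mu=0$ and the term $u\cdot\nabla h$ is deleted, \eqref{pert} becomes the transport model of Liu and Luo \cite{LL}. Building on Pappalettera's work on passive scalars \cite{Pap} and on the scaling limits of \cite{Gal,FGL}, they proved finite time mixing and enhanced dissipation for that model. Their viscosity is fixed, and their flow is strong, of small scale and close to white noise. The purpose of such models is to explain how one part of a fluid damps another. The term they omit describes the action of the perturbation on the background. It is of the same order as $b\cdot\nabla\xi$, it destroys the maximum principle, and it is responsible for hydrodynamic instabilities. We keep this term, and we take the background at the largest scale.

For passive scalars in random flows, exponential mixing uniformly in the diffusivity was proved in \cite{BBPS2}, and decay in negative Sobolev norms without loss of derivatives in \cite{BFP}. For active scalars, Luo, Tang and Zhao \cite{LTZ} treated a regularized Euler equation with transport noise. Agresti, Cooperman and Flynn \cite{ACF} treated a weakly active scalar in a hyperviscous fluid, and raised the question of an inviscid counterpart.

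For the true Euler equations, nonlinear inviscid damping is known near monotone shear flows, at polynomial rates and for Gevrey perturbations \cite{BM,IJ,MZ1}. In periodic geometry it fails near Couette flow at low regularity \cite{LZ}; see \cite{GL} for a different mechanism in an infinite channel. With viscosity, the Sobolev stability threshold obtained for Couette flow in \cite{MZ2} is $\kappa^{1/3}$. For forces in $\cE$, Marchioro's argument \cite{Mar} shows that $(1-\Pi)\omega$ decays, but only at a rate of order $\kappa$.

We write $e_k=e^{ik\cdot x}$, $\|\cdot\|$ for the $L^2$ norm and for operator norms on $L^2$, $|\cdot|$ for the $L^2$ norm on $\cE$, and $\|\theta\|_{H^\sigma}^2=\sum_{k\neq0}|k|^{2\sigma}|\hat\theta_k|^2$. We also put
$$\zeta=(1-\Pi)\omega,\qquad m=\Pi\xi,\qquad\text{so that}\quad \xi=m+\zeta .$$
Our first result is exponential inviscid damping in the Yudovich class, together with enhanced dissipation in time $O(\log(1/\kappa))$.

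\begin{theorem}\label{thm1}
Let $\nu,\alpha>0$ be arbitrary. There are $s\in(0,\frac12)$ and $\lambda,\kappa_0,C>0$, depending only on $\nu,\alpha$, with the following property. For all $\kappa\in[0,\kappa_0]$, $\mu\ge0$, $h_0\in\cE$ and mean-zero $\xi_0\in L^\infty(\T^2)$, there is a random variable $K\ge1$ with $\E K\le Ce^{|h_0|}$ such that, on the event $\{K\|\xi_0\|_{L^\infty}<1\}$, the solution of \eqref{NS} with $\omega_0=h_0+\xi_0$ satisfies
\begin{equation}\label{damp}
\|\zeta_t\|_{H^{-s}}\le Ke^{-\lambda t}\|\zeta_0\|_{H^{-s}},\qquad \|\xi_t\|_{L^\infty}\le K\|\xi_0\|_{L^\infty}\qquad\text{for all }t\ge0,
\end{equation}
and, if $\kappa>0$,
\begin{equation}\label{enh}
\|\zeta_t\|\le CK\kappa^{-s/2}e^{-\lambda t}\|\zeta_0\|\qquad\text{for all }t\ge0 .
\end{equation}
This event has probability at least $1-Ce^{|h_0|}\|\xi_0\|_{L^\infty}$.
\end{theorem}

The modes in $\cE$ must be factored out: if $\kappa=\mu=0$, then $h+m$ is a solution for every constant $m\in\cE$. In that case $v_t-b_t$ converges exponentially in $L^2$ to a constant element of $\nabla^\perp\cE$, while $\|\nabla\omega_t\|$ grows exponentially unless $\zeta_0=0$. The damping cannot be faster than exponential (Remark \ref{rem}).

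The smallness of $\xi_0$ is relative to the force. The scaling $\omega\mapsto A\omega(At,\cdot)$ multiplies $\nu,\alpha,\kappa,\mu$ by $A$. With $h_0=0$ and $A$ large, the theorem therefore applies to any given ball of $L^\infty$, with any given rate and with probability as close to one as we wish.

The second result concerns a sustained cascade. Let $g_1,\dots,g_I$ be nonzero real trigonometric polynomials orthogonal to constants and to $\cE$. Let $B=\sum_ig_iB^i$, where the $B^i$ are independent Brownian motions, independent of $W$. We start the fluid from rest and consider
\begin{equation}\label{SNS}
d\omega+v\cdot\nabla\omega\,dt=\big[\kappa\Delta\omega-(\alpha-\kappa)\Pi\omega\big]dt+\alpha\sqrt\nu\,dW+\delta\,dB,\qquad\omega_0=0 .
\end{equation}
The force is white in time and involves finitely many modes. Outside $\cE$, viscosity is the only dissipation.

\begin{theorem}\label{thm2}
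There are $c,C,N_0>0$, depending only on $\nu,\alpha$ and the $g_i$, such that the following holds. For every $n\ge1$ there is $\kappa_n>0$ such that, whenever
$$0<\kappa\le\kappa_n,\qquad \ell:=\log(1/\kappa),\qquad 0<\delta\le\ell^{-16},\qquad \ell^7\le\cT\le\kappa^{-n},$$
the solution of \eqref{SNS} satisfies
\begin{equation}\label{k3}
\frac{c\,\delta^2}{N^2}\le\frac1\cT\int_0^\cT\sum_{N\le|k|\le2N}\E|\hat v_k(t)|^2\,dt\le\frac{C\delta^2}{N^2}\qquad\text{for all } N_0\le N\le c\,\kappa^{-1/2}.
\end{equation}
\end{theorem}

This is the dyadic form of the spectrum $E(k)\sim k^{-3}$ predicted by Kraichnan \cite{Kra1} and Batchelor \cite{Bat} for the enstrophy cascade. Earlier rigorous work on the Navier--Stokes equations includes Constantin's upper bound in terms of $\|\nabla v\|_{L^\infty}$ \cite{Con} and the conditional flux laws of \cite{BCPW}. For passive scalars, a cumulative law was proved in \cite{BBPS3} and lower bounds on annuli in \cite{CR}. We know of no published proof of a two-sided law such as \eqref{k3} for the Navier--Stokes equations.

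The scope of both theorems should be stated plainly. Theorem \ref{thm1} is a local stability result, and its exceptional event may depend on $\xi_0$. Theorem \ref{thm2} describes a cascade dominated by the strain of the largest scale. The Reynolds number $\delta/\kappa$ of the cascading part may be as large as $\kappa^{-1}\ell^{-16}$, but $\delta$ is not of order one. (Heuristically, some logarithmic smallness is needed for a pure power law, since the cascade's own strain produces Kraichnan's logarithmic correction \cite{Kra2}.) The time window may exceed any fixed power of the viscous time, but we make no claim about the invariant measure.

We now describe the method. Enstrophy minus energy is insensitive to forces in $\cE$ \cite{Mar}. This makes the linearized inviscid evolution unitary in a suitable variable, a fact used for Kolmogorov flows in \cite{LX}. We show that this random unitary evolution increases the mean of $\log|k|$ at a linear rate, in expectation and for \emph{every} initial state. This is a positive commutator estimate in the spirit of Mourre \cite{Mou}. At high frequencies it comes from the Lagrangian chaos of \cite{BBPS1}. At low frequencies it comes from a random version of the RAGE theorem, whose relevance to fluid mixing was discovered in \cite{CKRZ}. The two-point motion used in \cite{BBPS2,BFP} is not available here, because the linearized equation is nonlocal.

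The nonlinear solution is not close to the linear one, since $u$ displaces small scales by many wavelengths. We therefore compare only their norms; a related stability principle for transport equations appears in \cite{ACF}. A commutator estimate modelled on Constantin, E and Titi \cite{CET} bounds the relative error by $\|\zeta\|_{L^\infty}$, with no logarithmic loss.

Section 2 collects the tools. Section 3 states the positive commutator estimate, Proposition \ref{main}, and draws its consequences. The two theorems are proved in Section 4, and Proposition \ref{main} in Section 5.

\section{Preparations}

Constants $c,C$ may depend on $\nu,\alpha$ and the $g_i$. We write $\E_y$ for the expectation when $h_0=y$, $\pi$ for the invariant Gaussian measure of $h$, and $\mathcal F_t$ for the filtration of $(W,B)$. We put $\Lambda=(-\Delta)^{1/2}$ and $\|a\|_\Lip=\|a\|_{L^\infty}+\|\nabla a\|_{L^\infty}$. Operators act on mean-zero functions, complexified when convenient, and ``smooth'' means smooth in space.

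The coefficients of \eqref{pert} are smooth and continuous in time, so the classical theory applies pathwise \cite{Yud,MB}. There is a unique global solution with bounded vorticity, and it is smooth if $\xi_0$ is smooth. On bounded sets of $L^\infty$ it depends continuously on $\xi_0$ in the $H^{-1}$ topology. Equation \eqref{SNS} is handled in the same way after subtracting $h+\delta B$.

Let $\cH$ be the space of mean-zero $L^2$ functions orthogonal to $\cE$. Let $J=(1-G)^{1/2}$, with symbol $J_k=(1-|k|^{-2})^{1/2}$. It vanishes on $\cE$, and $2^{-1/2}\le J\le1$ on $\cH$. For a divergence-free field $a$, define the skew-symmetric operator
$$L_a=-J\,(a\cdot\nabla)\,J .$$
Since $v\cdot\nabla G\omega=0$, we have $v\cdot\nabla\omega=v\cdot\nabla J^2\omega$. Hence, with $w:=J\omega=J\zeta\in\cH$, equation \eqref{NS} is equivalent to
\begin{equation}\label{w}
\partial_tw=L_vw+\kappa\Delta w,\qquad \dot m+(\kappa+\mu)m=-\Pi(v\cdot\nabla Jw),\qquad v=b+\nabla^\perp m+\nabla^\perp G\zeta .
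\end{equation}
The $H^\sigma$ norms of $w$ and $\zeta$ are equivalent. So are $\|\zeta\|_{L^\infty}$ and $\|Jw\|_{L^\infty}$, because $Jw=\zeta-G\zeta$ and $G$ maps $L^2$ to $L^\infty$. The next lemma replaces the maximum principle.

\begin{lemma}\label{max}
Let $v$ be smooth and divergence free, and let $z$ be a smooth $\cH$-valued solution of $\partial_tz=L_vz+\kappa\Delta z+F$ on $[t_0,t_1]$. Then
$$\sup_{[t_0,t_1]}\|Jz\|_{L^\infty}\le2\|Jz_{t_0}\|_{L^\infty}+2\int_{t_0}^{t_1}\|JF\|_{L^\infty}dt+C\Big(\int_{t_0}^{t_1}\|v\|_{L^\infty}^{1/2}\|v\,Jz\|_{H^{-1}}^{1/2}dt\Big)^2 .$$
\end{lemma}

\begin{proof}
The function $\chi=Jz$ solves $\partial_t\chi+v\cdot\nabla\chi-\kappa\Delta\chi=G\,\mathrm{div}(v\chi)+JF$. For any function $\theta$ and $\tau>0$, we have $\nabla G\theta=e^{\tau\Delta}\nabla G\theta+\int_0^\tau\nabla e^{r\Delta}\theta\,dr$. This is bounded in $L^\infty$ by $C\tau^{-1/2}\|\theta\|_{H^{-1}}+C\tau^{1/2}\|\theta\|_{L^\infty}$. Optimizing in $\tau$ gives
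$$\|G\,\mathrm{div}(v\chi)\|_{L^\infty}\le C\|v\chi\|_{H^{-1}}^{1/2}\|v\|_{L^\infty}^{1/2}\|\chi\|_{L^\infty}^{1/2}.$$
We conclude by the maximum principle and Young's inequality.
\end{proof}

For $s\in(0,\frac12)$ and $N\ge1$, let $p_N=(1+(\Lambda/N)^{2s})^{-1}$.

\begin{lemma}\label{comm}
Let $a$ be a smooth divergence-free field and $\theta$ a smooth mean-zero function. Then
\begin{align}
|\<\Lambda^{-2s}\theta,a\cdot\nabla\theta\>|&\le C\|\nabla a\|_{L^\infty}\|\theta\|_{H^{-s}}^2,\label{c1}\\
|\<\Lambda^{-2s}\theta,a\cdot\nabla\theta\>|&\le C_s\|a\|_{H^{1-s}}\|\theta\|_{H^{-s}}\|\theta\|_{L^\infty},\label{c2}\\
|\<Q\theta,a\cdot\nabla\theta\>|&\le C\|\nabla a\|_{L^\infty}\|\theta\|^2 .\label{c3}
\end{align}
Here $Q$ is $p_N$, $p_N^2$ or $q(\Lambda/N)$, where $q$ is a fixed smooth compactly supported function equal to $1$ near $0$. The constants do not depend on $N$.
\end{lemma}

\begin{proof}
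Composition with the time-$t$ flow of $a$ is an isometry of $L^2$ and has norm at most $e^{|t|\|\nabla a\|_{L^\infty}}$ on $H^1$. By interpolation and duality, its norm on $H^{-s}$ is at most $e^{s|t|\|\nabla a\|_{L^\infty}}$. Differentiating at $t=0$ gives \eqref{c1}.

For \eqref{c2}, write $\theta_\tau=e^{\tau\Delta}\theta$ and $\Lambda^{-2s}=c_s\int_0^\infty e^{2\tau\Delta}\tau^{s-1}d\tau$. As $\<\nabla\theta_\tau,a_\tau\theta_\tau\>=0$,
$$\<\Lambda^{-2s}\theta,a\cdot\nabla\theta\>=-c_s\int_0^\infty\<\nabla\theta_\tau,(a\theta)_\tau-a_\tau\theta_\tau\>\,\tau^{s-1}d\tau .$$
At each point, $(a\theta)_\tau-a_\tau\theta_\tau$ is a covariance with respect to the heat kernel. Its modulus is thus at most $\|\theta\|_{L^\infty}\big((|a|^2)_\tau-|a_\tau|^2\big)^{1/2}$. By the Cauchy--Schwarz inequality, the integral is bounded by
$$\|\theta\|_{L^\infty}\Big(\int_0^\infty\|\nabla\theta_\tau\|^2\tau^sd\tau\Big)^{1/2}\Big(\int_0^\infty\big(\|a\|^2-\|a_\tau\|^2\big)\tau^{s-2}d\tau\Big)^{1/2}.$$
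By Parseval's identity, the last two factors are multiples of $\|\theta\|_{H^{-s}}$ and $\|a\|_{H^{1-s}}$.

Finally, if $Q$ is the convolution with an even Schwartz function $\varrho$ on $\R^2$, then $2\<Q\theta,a\cdot\nabla\theta\>=\<[Q,a\cdot\nabla]\theta,\theta\>$ and
$$[Q,a\cdot\nabla]\theta(x)=\int\nabla\varrho(x')\cdot\big(a(x-x')-a(x)\big)\theta(x-x')\,dx' .$$
This gives \eqref{c3} with the dilation invariant constant $\int|x'||\nabla\varrho|\,dx'$, which covers $q(\Lambda/N)$ and $e^{\tau\Delta}$. The functions $(1+r^s)^{-1}$ and $(1+r^s)^{-2}$ are completely monotone and equal $1$ at $r=0$. By Bernstein's theorem, $p_N$ and $p_N^2$ are averages of the operators $e^{\tau\Delta}$ against probability measures.
\end{proof}

Let $S_{r,t}$ be the unitary propagator of $\partial_tw=L_bw$; it preserves $\cH$. Let $\Phi_{r,t}$ be the flow of $b$, and set
$$U_{r,t}\theta=\theta\circ\Phi_{r,t}^{-1},\qquad M_{r,t}=\int_r^t|h_{t'}|\,dt' .$$
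We omit $r$ when $r=0$. \emph{The constant multiplying $M$ in an exponent, as in $e^{CM}$ or $e^{CsM}$, is always absolute.} For example, the first two derivatives of $\Phi_{r,t}^{\pm1}$ are bounded by $Ce^{CM_{r,t}}$. With $j^\perp=(j_2,-j_1)$ and $J_0=0$, a direct computation gives
\begin{equation}\label{matrix}
L_be_k=\sum_{j\in\Z^2,\,|j|=1}\hat h_j\,(j^\perp\cdot k)\,J_kJ_{k+j}\,e_{k+j}.
\end{equation}
The operator $-b\cdot\nabla$ is given by the same formula without the factors $J$.

\begin{lemma}\label{lin}
The symmetric operator $\cC_t:=[\log\Lambda,L_{b_t}]$ satisfies $\|\cC_t\|\le C|h_t|$. For $|\sigma|\le3$,
\begin{equation}\label{conj}
\|\Lambda^\sigma L_b\Lambda^{-\sigma}-L_b\|\le C|\sigma||h| ,
\end{equation}
and $S_{r,t}^{\pm1}$, $U_{r,t}^{\pm1}$ have norm at most $e^{C|\sigma|M_{r,t}}$ on $H^\sigma$. For $|\sigma|\le2$,
$$\|S_{r,t}-U_{r,t}\|_{H^\sigma\to H^{\sigma+1}}\le Ce^{CM_{r,t}} .$$
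\end{lemma}

\begin{proof}
The matrix \eqref{matrix} connects only nearest neighbours $k,k'$ of $\Z^2\setminus\{0\}$, and its entries are $O(|h||k|)$. A nearest-neighbour matrix with entries bounded by $\epsilon$ has norm at most $4\epsilon$. Since $\log|k'|-\log|k|=O(|k|^{-1})$, we obtain the bound on $\cC_t$, as well as \eqref{conj} and its analogue for $b\cdot\nabla$. Gronwall's lemma gives the bounds on $H^\sigma$. Since $1-J_kJ_{k'}=O(|k|^{-2})$, the operator $L_b+b\cdot\nabla$ maps $H^\sigma$ to $H^{\sigma+1}$ with norm $O(|h|)$. Duhamel's formula gives the last claim.
\end{proof}

\section{Useful Estimates}

The change in the logarithm of the frequency along the linearized flow is measured by the bounded operator
$$\cD_t:=\int_0^tS_r^*\,\cC_r\,S_r\,dr=S_t^*(\log\Lambda)S_t-\log\Lambda .$$
Our main technical estimate, proved in Section 5, is the following.

\begin{proposition}\label{main}
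There are $T_1\ge1$ and $c,C>0$ such that, for all $n\in\mathbb N$, $y\in\cE$ and $w\in\cH$,
$$\E_y\<\cD_{nT_1}w,w\>\ge\big(cn-C(1+|y|^2)\big)\|w\|^2 .$$
\end{proposition}

An \emph{$s$-weight} is a smooth function $\phi:\R\to(0,\infty)$, bounded on $[0,\infty)$, such that $\psi:=-\phi'>0$ and $|\psi'|\le2s\psi$. We use the same letters for the multipliers $\phi(\log\Lambda)$ and $\psi(\log\Lambda)$. We need two examples:
\begin{equation}\label{weights}
\phi=\frac{\Lambda^{-2s}}{2s},\quad\psi=\Lambda^{-2s};\qquad\text{and}\qquad\phi=\frac{p_N}{2s},\quad\psi=p_N-p_N^2 .
\end{equation}
To an $s$-weight we associate the functional $V(y,w)=\<(\phi+e^{|y|}\psi)w,w\>$.

\begin{proposition}\label{step}
There is $T\ge1$ such that, for all sufficiently small $s>0$, all $s$-weights, $y\in\cE$ and $w\in\cH$,
\begin{equation}\label{drift}
\E_yV(h_T,S_Tw)\le V(y,w)-\tfrac12e^{|y|}\<\psi w,w\> .
\end{equation}
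Moreover, given any $C_*>0$, we have for all sufficiently small $s$
\begin{equation}\label{mom}
\E_y\,e^{|h_T|+C_*sM_T}\le C_1e^{|y|/2},\qquad C_1:=2\int e^{|y'|}\pi(dy') .
\end{equation}
\end{proposition}

\begin{proof}
Let $T=nT_1$, with $n$ to be chosen and $e^{-\alpha T}\le\frac14$. Write $M=M_T$ and $\Psi=\psi^{1/2}$. At neighbouring frequencies, and between them, $\psi$ varies by a factor $1+O(s/|k|)$. By \eqref{matrix} and the mean value theorem,
$$\|\Psi L_{b_t}\Psi^{-1}-L_{b_t}\|+\|\Psi^{-1}[\phi,L_{b_t}]\Psi^{-1}+\cC_t\|\le Cs|h_t| .$$
Hence $\hat S_t:=\Psi S_t\Psi^{-1}$ satisfies $\|\hat S_t\|\le e^{CsM}$ and $\|\hat S_t-S_t\|\le CsMe^{CsM}$ for $t\le T$. Also,
$$\frac d{dt}\<\phi S_tw,S_tw\>=\big\<\Psi^{-1}[\phi,L_{b_t}]\Psi^{-1}\hat S_t\Psi w,\hat S_t\Psi w\big\> .$$
Integrating, we find
$$\<\phi S_Tw,S_Tw\>\le\<\phi w,w\>-\<\cD_T\Psi w,\Psi w\>+Cs(1+M)^2e^{CsM}\|\Psi w\|^2 ,$$
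while $\<\psi S_Tw,S_Tw\>\le e^{CsM}\|\Psi w\|^2$.

Now $h_t=e^{-\alpha t}y+h_t^0$, where $h^0$ is the process started at $0$. So $M\le|y|/\alpha+\int_0^T|h^0_t|\,dt$, and $\E e^{|h^0_T|}\le C_1/2$. By dominated convergence, for $s$ small depending on $T$, we get \eqref{mom} and $\E_y[Cs(1+M)^2e^{CsM}]\le e^{|y|/2}$. Proposition \ref{main} then yields
$$\E_yV(h_T,S_Tw)-V(y,w)\le\Big(-cn+C(1+|y|^2)+(1+C_1)e^{|y|/2}-e^{|y|}\Big)\|\Psi w\|^2 .$$
The constants $c,C,C_1$ do not depend on $n$. For $n$ large, the bracket is therefore at most $-\frac12e^{|y|}$ for all $y$.
\end{proof}

The next lemma controls the effect of the remaining terms of \eqref{w} on these functionals.

\begin{lemma}\label{pertlem}
Let $r\le t$, $S=S_{r,t}$ and $M=M_{r,t}$. Let $(\Theta,\sigma)$ be $(\Lambda^{-2s},s)$, $(p_N,0)$ or $(p_N^2,0)$, and put $A=S^*\Theta S$. For smooth $w\in\cH$ and smooth divergence-free $a$,
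\begin{align}
|\<Aw,L_aw\>|+|\<Aw,a\cdot\nabla w\>|&\le C_se^{CM}\|a\|_\Lip\|w\|_{H^{-\sigma}}^2,\label{p1}\\
\Big|\<Aw,\Delta w\>+\sum_{i=1}^2\<A\partial_iw,\partial_iw\>\Big|&\le C_se^{CM}\|w\|_{H^{-\sigma}}\|\nabla w\|_{H^{-\sigma}} .\label{p2}
\end{align}
If $\Theta=\Lambda^{-2s}$, $w=J\zeta$ with $\zeta\in\cH$, and $a=\nabla^\perp G\zeta$, then also
\begin{equation}\label{p3}
|\<Aw,L_aw\>|\le C_se^{CM}\|\zeta\|_{L^\infty}\|w\|_{H^{-s}}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $U=U_{r,t}$, and let $J^{-1}$ be the inverse of $J$ on $\cH$, extended by $0$ on $\cE$. The operators $J^{\pm1}-1$ gain two derivatives. By Lemma \ref{lin}, $S-U$ and its adjoint gain one. Hence each of $A$, $JAJ^{-1}$ and $JAJ$ has the form
$$U^*\Theta U+A',\qquad\|A'\|_{H^{-\sigma}\to H^{1+\sigma}}\le Ce^{CM}.$$
Up to sign, the two expressions in \eqref{p1} equal
\begin{equation}\label{split}
\<\Theta U\theta,\tilde a\cdot\nabla U\theta\>-\<a\cdot\nabla A'\theta,\theta\>,\qquad\tilde a=(D\Phi_{r,t}\,a)\circ\Phi_{r,t}^{-1},
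\end{equation}
with $\theta=Jw$ and $\theta=w$ respectively. The field $\tilde a$ is divergence free and $\|\tilde a\|_\Lip\le Ce^{CM}\|a\|_\Lip$. The first term is bounded by \eqref{c1} or \eqref{c3}. The second is at most $C\|a\|_\Lip\|A'\theta\|_{H^{1+\sigma}}\|\theta\|_{H^{-\sigma}}$. This proves \eqref{p1}.

Taking $a$ constant in \eqref{p1} and polarizing, we see that the symmetric operator $[A,\partial_i]$ on $\cH$ has norm at most $C_se^{CM}$ from $H^{-\sigma}$ to $H^\sigma$. The left side of \eqref{p2} is $|\sum_i\<[A,\partial_i]w,\partial_iw\>|$, so \eqref{p2} follows.

In the last case $a\cdot\nabla G\zeta=0$, so that $\<Aw,L_aw\>=-\<JAJ\zeta,a\cdot\nabla\zeta\>$. This has the form \eqref{split} with $\theta=\zeta$. We bound the first term by \eqref{c2}, using $\|U\zeta\|_{L^\infty}=\|\zeta\|_{L^\infty}$ and $\|\tilde a\|_{H^{1-s}}\le Ce^{CM}\|\zeta\|_{H^{-s}}$. The second term is at most $\|a\|\,\|\nabla A'\zeta\|\,\|\zeta\|_{L^\infty}$, and $\|a\|\le\|\zeta\|_{H^{-s}}$.
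\end{proof}

We now fix $T$ and $s\in(0,\frac12)$ as in Proposition \ref{step}, with $C_*$ larger than the absolute constants in the exponents of the next proof. From here on, constants may depend on $T$ and $s$.

\begin{proposition}\label{decay}
There are $\rho\in(0,1)$ and $\kappa_0,\lambda,C>0$ with the following property. Let $\kappa\in[0,\kappa_0]$ and $r\ge0$. Let $w$ be a smooth adapted $\cH$-valued solution of
$$\partial_tw=L_{b+u}w+\kappa\Delta w,\qquad t\ge r,$$
with $w_r$ deterministic and $u$ adapted, smooth and divergence free. Suppose that at each time one of the following holds:
\begin{itemize}
\item[\rm(i)] $\|u\|_\Lip\le\rho$;
\item[\rm(ii)] $u=a+\nabla^\perp G\zeta$, where $\zeta\in\cH$, $J\zeta=w$ and $\|a\|_\Lip+\|\zeta\|_{L^\infty}\le\rho$.
\end{itemize}
Then
$$\E\Big[\sup_{t\ge r}e^{2\lambda(t-r)}\|w_t\|_{H^{-s}}^2\Big]\le C\,\E\big[e^{|h_r|}\big]\,\|w_r\|_{H^{-s}}^2 .$$
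\end{proposition}

\begin{proof}
We condition on $\mathcal F_r$ and shift time, so that $r=0$ and $h_0=y$. Put $M=M_T$ and $\epsilon=\rho+\kappa_0$. By \eqref{conj} and Lemma \ref{pertlem} with $S=1$, we have $\frac d{dt}\|w\|_{H^{-s}}^2\le(Cs|h|+C_s\rho)\|w\|_{H^{-s}}^2$. For $\rho$ small, this gives
\begin{equation}\label{crude}
\sup_{t\le T}\|w_t\|_{H^{-s}}^2\le2e^{CsM}\|w_0\|_{H^{-s}}^2 .
\end{equation}
Next let $Y(t)=\|S_{t,T}w_t\|_{H^{-s}}^2=\<A_tw_t,w_t\>$, where $A_t=S_{t,T}^*\Lambda^{-2s}S_{t,T}$. The term $L_b$ cancels on differentiation:
$$\dot Y=2\<A_tw,L_uw+\kappa\Delta w\> .$$
By Lemma \ref{lin}, $\<A_t\theta,\theta\>\ge e^{-CM}\|\theta\|_{H^{-s}}^2$. Hence \eqref{p2} and Young's inequality give $\<A_tw,\Delta w\>\le Ce^{CM}\|w\|_{H^{-s}}^2$. Together with \eqref{p1} and \eqref{p3}, this yields $\dot Y\le C\epsilon e^{CM}Y$.

We also have $Y(0)\le e^{CsM}\|w_0\|_{H^{-s}}^2$, the bound \eqref{crude} on $Y(T)$, and $\min\{2,e^x-1\}\le2x^s$ for $x\ge0$. Therefore
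$$\|w_T\|_{H^{-s}}^2=Y(T)\le\|S_Tw_0\|_{H^{-s}}^2+C\epsilon^se^{CsM}\|w_0\|_{H^{-s}}^2 .$$
Take the first weight in \eqref{weights}, for which $V(y,w)=(\frac1{2s}+e^{|y|})\|w\|_{H^{-s}}^2$. By \eqref{drift} and \eqref{mom},
$$\E_yV(h_T,w_T)\le V(y,w_0)-(\tfrac12-C\epsilon^s)e^{|y|}\|w_0\|_{H^{-s}}^2\le e^{-4\lambda T}V(y,w_0)$$
for some $\lambda>0$, if $\epsilon$ is small.

The same argument applies on $[nT,(n+1)T]$, conditionally on $\mathcal F_{nT}$. Thus $\E V(h_{nT},w_{nT})\le e^{-4\lambda nT}V(y,w_0)$. By \eqref{crude} and \eqref{mom}, the expected supremum of $\|w_t\|_{H^{-s}}^2$ on this interval is at most $C\,\E V(h_{nT},w_{nT})$. It remains to sum over $n$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm1}}

Suppose first that $\xi_0$ is smooth, and let $\epsilon_0=\|\xi_0\|_{L^\infty}$. Define
$$\tau=\inf\{t\ge0:\ \|\nabla^\perp m_t\|_\Lip+\|\zeta_t\|_{L^\infty}\ge\rho\}.$$
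Let $\tilde w$ solve $\partial_t\tilde w=L_{b+u\mathbf 1_{t<\tau}}\tilde w+\kappa\Delta\tilde w$ with $\tilde w_0=w_0$. Then $\tilde w=w$ up to time $\tau$. Condition (ii) of Proposition \ref{decay} holds before $\tau$, and condition (i) holds afterwards. So there is $K_0\geq 1$ with $\E K_0^2\le Ce^{|h_0|}$ and
\begin{equation}\label{K0}
\|w_t\|_{H^{-s}}\le K_0e^{-\lambda t}\|w_0\|_{H^{-s}},\qquad t\le\tau .
\end{equation}
For $t<\tau$ we have $\|v\|_{L^\infty}\le C(1+|h|)$, and
\begin{equation}\label{source}
\|v\,Jw\|_{H^{-1}}\le C|h+m|\,\|w\|_{H^{-1}}+\|\nabla G\zeta\|\,\|Jw\|_{L^\infty}\le C(1+|h|)\|w\|_{H^{-s}} .
\end{equation}
Also, $|\Pi(v\cdot\nabla Jw)|\le C\|v\,Jw\|_{H^{-1}}$. Put $Z=\int_0^\infty(1+|h_t|)e^{-\lambda t/2}dt$. Lemma \ref{max} and the equation for $m$ in \eqref{w} give, for $t\le\tau$,
$$\|\zeta_t\|_{L^\infty}\le C\epsilon_0(1+K_0Z^2),\qquad|m_t|\le C\epsilon_0(1+K_0Z).$$
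Let $K=C'K_0(1+Z^2)$, with $C'$ so large that, for $t\le\tau$, both inequalities in \eqref{damp} hold and
$$\|\nabla^\perp m_t\|_\Lip+\|\zeta_t\|_{L^\infty}\le\rho K\epsilon_0 .$$
If $K\epsilon_0<1$, continuity forces $\tau=\infty$, which proves \eqref{damp}. Since $\E Z^4\le C(1+|h_0|)^4$, the Cauchy--Schwarz inequality gives $\E K\le Ce^{|h_0|}$. Markov's inequality gives the bound on the probability.

For $\kappa>0$, choose $N^2=2\lambda/\kappa$. Since $\|\nabla w\|^2\ge N^2(\|w\|^2-N^{2s}\|w\|_{H^{-s}}^2)$,
$$\frac d{dt}\|w\|^2=-2\kappa\|\nabla w\|^2\le-4\lambda\|w\|^2+4\lambda N^{2s}\|w\|_{H^{-s}}^2 .$$
Inserting \eqref{K0} and integrating, we obtain \eqref{enh}.

For general $\xi_0\in L^\infty$, apply the above to $e^{\Delta/i}\xi_0$, $i\ge1$. This regularization increases none of the norms involved. Let $K^{(i)}$ be the corresponding constants and $K=\liminf_iK^{(i)}$. Fatou's lemma bounds $\E K$. On $\{K\epsilon_0<1\}$, the estimates hold along a subsequence with $K^{(i)}\to K$. They pass to the limit by continuous dependence on the data and weak lower semicontinuity of the norms. \qed

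\begin{remark}\label{rem}\rm
On the event of the theorem, \eqref{source} gives $|\dot m+(\kappa+\mu)m|\le C(1+|h|)\|\zeta\|_{H^{-s}}$. So $m_t$ converges exponentially, and its limit is $0$ if $\kappa+\mu>0$.

Now let $\kappa=0$, with $\xi_0$ smooth and $\zeta_0\ne0$. Then $\|w_t\|$ is constant. The inequality $\|w\|^{1+s}\le\|w\|_{H^{-s}}\|w\|_{H^1}^s$ shows that $\|\nabla\omega_t\|$ grows at least like $e^{\lambda t/s}$. The estimates behind \eqref{crude} are two-sided, so $\|w_t\|_{H^{-s}}\ge e^{-C(t+M_t)}\|w_0\|_{H^{-s}}$. As $M_t/t$ converges almost surely, the damping is not faster than exponential.
\end{remark}

\subsection{Proof of Theorem \ref{thm2}}

Let $h$ solve \eqref{OU} with $h_0=0$; all exponential moments of $|h_t|$ are bounded in time. Equation \eqref{SNS} is equivalent to \eqref{w} with $\kappa+\mu=\alpha$, zero initial data, and the extra term $\delta J\,dB$ in the equation for $w$. Constants $C_n$ may depend on $n$, and we take $\kappa$ small depending on $n$ without further comment. Set
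$$\cT_*=2\kappa^{-n},\qquad\tau=\inf\{t:\|u_t\|_\Lip\ge\delta\ell^9\},\qquad\tilde u=u\mathbf 1_{t<\tau},\qquad\tilde v=b+\tilde u .$$
Note that $\delta\ell^9\le\rho$. Let $\tilde S_{r,t}$ be the propagator of $L_{\tilde v}+\kappa\Delta$, which is a contraction of $\cH$. Let $\tilde w$ solve
\begin{equation}\label{tw}
d\tilde w=(L_{\tilde v}+\kappa\Delta)\tilde w\,dt+\delta J\,dB,\qquad\tilde w_0=0 .
\end{equation}
Then $\tilde w=w$ up to time $\tau$. With $\eta=\sum_i\|Jg_i\|^2>0$, It\^o's formula gives
\begin{equation}\label{ito}
2\kappa\int_0^t\E\|\nabla\tilde w\|^2dr\le\eta\delta^2t,\qquad\E\|w_t\|^8+\E\|\tilde w_t\|^8\le C\delta^8t^4 .
\end{equation}

\emph{Step 1: decay of the propagator in operator norm.}
Let $j\in\mathbb N$, let $\theta_j\in\cH$ be any unit vector, and put $\theta_t=\tilde S_{j,t}\theta_j$. Then $2\kappa\int_j^\infty\|\nabla\theta\|^2dt\le1$. For $j\le r\le t$ we have $\|\theta_t\|_{H^{-s}}\le R_{r,t}\|\nabla\theta_r\|$, where
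$$R_{r,t}^2=\sum_{|k|>1}|k|^{-2}\|\tilde S_{r,t}e_k\|_{H^{-s}}^2 .$$
Proposition \ref{decay} and $\sum|k|^{-2-2s}<\infty$ give $\E R_{r,t}^2\le Ce^{-2\lambda(t-r)}$. Averaging over $r$, we get $\|\theta_t\|_{H^{-s}}^2\le\kappa^{-1}\int_j^{j+1}R_{r,t}^2\,dr$ for $t\ge j+1$. Moreover $\|\theta\|^2\le\|\theta\|_{H^{-s}}\|\nabla\theta\|$, and $\|\theta_t\|$ is nonincreasing, so
$$\|\theta_{t+1}\|^4\le\kappa^{-1}\int_t^{t+1}\|\theta_{t'}\|_{H^{-s}}^2\,dt' .$$
The resulting bound does not depend on $\theta_j$. Hence $\E\|\tilde S_{j,j+t}\|^4\le C\kappa^{-2}e^{-2\lambda t}$ for $t\ge2$.

By Markov's inequality, Gaussian tail bounds and a union bound, there are an integer $t_*\le C_n\ell$ and an event $\Omega_*$ with $\P(\Omega_*^c)\le\kappa^{4n+4}$ on which
\begin{equation}\label{good}
\|\tilde S_{j,j+t_*}\|\le\kappa^{n+4},\qquad|h_t|\le\ell,\qquad\max_i|B^i_t-B^i_r|\le C_n\ell
\end{equation}
for all $j,t,r\le\cT_*$ with $|t-r|\le t_*+2$.

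\emph{Step 2: $\tau>\cT_*$ on $\Omega_*$.}
We work on $\Omega_*$ and on $[0,\cT_*]$, where $\|\tilde v\|_\Lip\le C\ell$. Suppose $\partial_tz=(L_{\tilde v}+\kappa\Delta)z+F$. From $\|L_{\tilde v}z\|_{H^1}\le C\ell\|z\|_{H^2}$ and $\|z\|_{H^2}^3\le\|z\|\,\|z\|_{H^3}^2$ we obtain
\begin{equation}\label{H2}
\frac d{dt}\|z\|_{H^2}^2+\kappa\|z\|_{H^3}^2\le C\kappa^{-5}\ell^6\|z\|^2+C\kappa^{-1}\|F\|_{H^1}^2 .
\end{equation}
If $F=0$ and $\|z\|\le1$, then $Y=\|z\|_{H^2}^2$ obeys $\dot Y+\kappa Y^{3/2}\le C\kappa^{-5}\ell^6$. So $Y\le C\kappa^{-4}\ell^4$ after unit time, and in particular
\begin{equation}\label{smooth}
\|\tilde S_{r,t}\|_{L^2\to H^2}\le\kappa^{-3},\qquad t\ge r+1 .
\end{equation}

Let $w^j$ solve the equation in \eqref{tw} for $t\ge j$, with $w^j_j=0$. Then $z=w^j-\delta J(B_t-B_j)$ solves the equation above with $F=\delta(L_{\tilde v}+\kappa\Delta)J(B_t-B_j)$. For $t\le j+t_*+2$, \eqref{good} gives $\|F\|_{H^1}+\|JF\|_{L^\infty}\le C_n\delta\ell^2$. We apply in turn the $L^2$ estimate, Lemma \ref{max} with $\|\tilde v\,Jz\|_{H^{-1}}\le C\ell\|z\|$, and \eqref{H2}. For such $t$ they give
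$$\|w^j_t\|\le C_n\delta\ell^3,\qquad\|Jw^j_t\|_{L^\infty}\le C_n\delta\ell^7,\qquad\|w^j_t\|_{H^2}\le\kappa^{-3}\delta .$$
We have $\tilde w_t=\tilde S_{j,t}\tilde w_j+w^j_t$. Using this on successive unit intervals gives $\|\tilde w_j\|\le C_n\delta\ell^3\cT_*$. If $t\le t_*+2$, take $j=0$, so that $\tilde w_t=w^0_t$. Otherwise take $j=\lfloor t\rfloor-t_*-1$. Then \eqref{good} and \eqref{smooth} give
$$\|\tilde S_{j,t}\tilde w_j\|_{H^2}\le\kappa^{-3}\kappa^{n+4}C_n\delta\ell^3\cT_*\le\delta .$$
Thus, for all $t\le\cT_*$,
\begin{equation}\label{path}
\|\tilde w_t\|\le C_n\delta\ell^3,\qquad\|J\tilde w_t\|_{L^\infty}\le C_n\delta\ell^7,\qquad\|\tilde w_t\|_{H^2}\le2\kappa^{-3}\delta .
\end{equation}

For $t\le\tau\wedge\cT_*$ these bounds apply to $w$. A Littlewood--Paley decomposition, split at frequency $\kappa^{-3}$, gives
$$\|\nabla^\perp G\zeta\|_\Lip\le C\ell\|\zeta\|_{L^\infty}+C\kappa^3\|\zeta\|_{H^2}\le C_n\delta\ell^8 .$$
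The equation for $m$ gives $|m|\le C\sup(\|v\|_{L^\infty}\|w\|)\le C_n\delta\ell^4$. So $\|u\|_\Lip\le C_n\delta\ell^8<\delta\ell^9$, and by continuity $\tau>\cT_*$.

Using \eqref{path} on $\Omega_*$ and \eqref{ito} on its complement, we conclude that
\begin{equation}\label{transfer}
\big(\E\|\tilde w_t\|^4\big)^{1/2}\le C_n\delta^2\ell^6,\qquad\E\|w_t-\tilde w_t\|^2\le C\delta^2\kappa,\qquad t\le\cT_* .
\end{equation}
Write $\av X=\cT^{-1}\int_0^\cT\E X_t\,dt$ and $X_N=\sum_{N\le|k|\le2N}|\<\tilde w,e_k\>|^2$. We have $|\hat v_k|=|k|^{-1}J_k^{-1}|\hat w_k|$ for $|k|>1$. By \eqref{transfer}, it now suffices to show that $c\delta^2\le\av{X_N}\le C\delta^2$.

\emph{Step 3: the upper bound.}
Take the second weight in \eqref{weights}, with any $N\ge1$, and let $\mathcal V(t)=\E V(h_t,\tilde w_t)$. Fix $t\le\cT$ and put
$$A_r=S_{r,t+T}^*\big(\phi+e^{|h_{t+T}|}\psi\big)S_{r,t+T}\ge0,\qquad t\le r\le t+T .$$
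These operators depend only on $W$. Since $B$ is independent of $W$, we may apply It\^o's formula conditionally on $W$:
$$\mathcal V(t+T)=\E\<A_t\tilde w_t,\tilde w_t\>+\E\int_t^{t+T}\Big(2\<A_r\tilde w,L_{\tilde u}\tilde w+\kappa\Delta\tilde w\>+\delta^2\sum_i\<A_rJg_i,Jg_i\>\Big)dr .$$
By the Markov property and \eqref{drift}, the first term is at most $\mathcal V(t)-\frac12\E[e^{|h_t|}\<\psi\tilde w_t,\tilde w_t\>]$. Let $Z_t=e^{|h_{t+T}|+CM_{t,t+T}}$, all of whose moments are bounded in $t$. By Lemma \ref{pertlem} with $\sigma=0$, the integrand is at most
$$CZ_t\big(\delta\ell^9\|\tilde w\|^2+\kappa\|\tilde w\|\,\|\nabla\tilde w\|+\delta^2\big)\le CZ_t^2\big((\delta\ell^9+\kappa)\|\tilde w\|^2+\delta^2\big)+\kappa\|\nabla\tilde w\|^2 .$$
Since $C_n(\delta\ell^9+\kappa)\ell^6\le1$, \eqref{transfer} yields
$$\mathcal V(t+T)-\mathcal V(t)+\tfrac12\E\big[e^{|h_t|}\<\psi\tilde w_t,\tilde w_t\>\big]\le C\delta^2+\kappa\int_t^{t+T}\E\|\nabla\tilde w\|^2dr .$$
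We average over $t\in[0,\cT]$. We use \eqref{ito}, the positivity of $\mathcal V$, and the bound $\mathcal V\le C\delta^2$ on $[0,T]$. As $\psi\ge\frac29$ for $N\le|k|\le2N$, the result is
\begin{equation}\label{upper}
\av{e^{|h|}X_N}\le C\delta^2\qquad\text{for all }N\ge1 .
\end{equation}

\emph{Step 4: the lower bound.}
Choose $N_0\ge4$ larger than all frequencies of the $g_i$, and let $N\ge N_0$. Let $Q=q(\Lambda/N)$, where $0\le q\le1$ is smooth, equals $1$ on $[0,\frac54]$ and vanishes on $[\frac74,\infty)$. It\^o's formula gives the flux balance
$$\eta\delta^2=\cT^{-1}\E\<Q\tilde w_\cT,\tilde w_\cT\>-\av{\<[Q,L_b]\tilde w,\tilde w\>}+2\av{\<QJ\tilde w,\tilde u\cdot\nabla J\tilde w\>}-2\kappa\av{\<Q\tilde w,\Delta\tilde w\>} .$$
By \eqref{transfer}, the first term is at most $C_n\delta^2/\ell$. By \eqref{matrix}, the entries of $[Q,L_b]$ are $O(|h|)$ and involve only frequencies in $[N,2N]$. So the second term is at most $C\av{|h|X_N}$. By \eqref{c3} and \eqref{transfer}, the third is at most $C_n\delta^3\ell^{15}\le C_n\delta^2/\ell$. Summing \eqref{upper} over dyadic shells bounds the fourth by $C\kappa N^2\delta^2$.

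If $N\le c\kappa^{-1/2}$ with $c$ small, it follows that $\av{|h|X_N}\ge c\delta^2$. Finally, by the Cauchy--Schwarz inequality and \eqref{upper},
$$\av{|h|X_N}^2\le\av{X_N}\av{|h|^2X_N}\le C\delta^2\av{X_N} .$$
Hence $\av{X_N}\ge c\delta^2$. \qed

\section{Proof of Proposition \ref{main}}

We first show that $\cD_t$ is positive in expectation at high frequencies. We then show that the solution spends a vanishing fraction of time at low frequencies, and finally combine the two facts. Let $P_N$ be the projection of $\cH$ onto the modes $|k|\le N$.

\subsection{Expansion of wave vectors}

We use one theorem on Lagrangian chaos, due to Bedrossian, Blumenthal and Punshon-Smith \cite[Section 1.2]{BBPS1}: \emph{there is $\lambda^+>0$ such that, for every $h_0\in\cE$, $x\in\T^2$ and unit vector $k\in\R^2$,}
\begin{equation}\label{chaos}
\liminf_{t\to\infty}\frac1t\log|D\Phi_t(x)k|\ge\lambda^+\qquad\text{almost surely.}
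\end{equation}
After a linear change of time, $b$ is their 2D Stokes system. The case where only our four modes are forced is included there explicitly. Since $\det D\Phi_t=1$, we have $|D\Phi_t^{-\top}k|=|D\Phi_tk^\perp|$, so \eqref{chaos} holds for $D\Phi_t^{-\top}$ too.

Let $x_t=\Phi_t(x)$, and let $k_t$ be the direction of $D\Phi_t(x)^{-\top}k$. Then $(h_t,x_t,k_t)$ is a Feller process on $\cE\times\T^2\times S^1$, and
\begin{equation}\label{sym}
\log|D\Phi_t(x)^{-\top}k|=\int_0^t\mathsf c(h_r,x_r,k_r)\,dr,\qquad\mathsf c(h,x,k)=-k\cdot\nabla b(x)\,k .
\end{equation}
Define $\gamma_t(y)=\inf_{x,\,|k|=1}\E_y\log|D\Phi_t(x)^{-\top}k|$.

\begin{lemma}\label{expand}
There is $T_0\ge1$ such that $\int\gamma_{T_0}\,d\pi>0$.
\end{lemma}

\begin{proof}
We use the standard Krylov--Bogoliubov argument. Fix $y$. Choose times $t_i\to\infty$ realizing $\liminf\gamma_t(y)/t$, and initial points realizing $\gamma_{t_i}(y)$ up to an error $1$. The mean occupation measures of the process on $[0,t_i]$ have bounded second moments in $h$. Along a subsequence they converge to a stationary measure $\mathfrak n$. As $|\mathsf c|\le C|h|$, \eqref{sym} gives $\liminf\gamma_t(y)/t=\int\mathsf c\,d\mathfrak n$.

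By Birkhoff's theorem and \eqref{chaos}, this integral is at least $\lambda^+$. Since $\gamma_t(y)/t\ge-C(1+|y|)$, Fatou's lemma completes the proof.
\end{proof}

\subsection{High frequencies}

Let $d(y)=\E_y\cD_{T_0}$, so that $\|d(y)\|\le C(1+|y|)$ by Lemma \ref{lin}. Define
$$d_N(y)=\inf\{\<d(y)w,w\>:\ w\in\cH,\ \|w\|=1,\ P_Nw=0\} .$$

\begin{lemma}\label{high}
There is $N$ such that $\int d_N\,d\pi>0$.
\end{lemma}

\begin{proof}
The functions $d_N$ increase with $N$. By Lemma \ref{expand} and monotone convergence, it suffices to show that $\lim_Nd_N(y)\ge\gamma_{T_0}(y)$ for each $y$.

Choose unit vectors $w_N$ with $P_Nw_N=0$ that realize $d_N(y)$ up to $1/N$. They tend weakly to $0$. Along a subsequence they have a microlocal defect measure \cite{Ger}. This is a probability measure $\mathfrak m$ on $\T^2\times S^1$ such that $\<Xw_N,w_N\>\to\int\sigma_X\,d\mathfrak m$ for every classical pseudodifferential operator $X$ of order $0$ with principal symbol $\sigma_X$. Compact operators contribute $0$ to such limits.

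Fix a path of $h$ and a time $t$. By \eqref{matrix}, $\cC_t$ is, up to a compact operator, of this type, with principal symbol
$$\sum_{|j|=1}\hat h_j(t)\,e_j(x)\,(j\cdot k)(j^\perp\cdot k)=\mathsf c(h_t,x,k),\qquad |k|=1 .$$
By Lemma \ref{lin}, $S_t-U_t$ is compact. By the rule for changing variables in a pseudodifferential operator, $S_t^*\cC_tS_t$ therefore has, up to a compact operator, the principal symbol $\mathsf c(h_t,x_t,k_t)$. Hence
$$\<S_t^*\cC_tS_tw_N,w_N\>\longrightarrow\int\mathsf c(h_t,x_t,k_t)\,\mathfrak m(dx,dk).$$
The left side is bounded by $C|h_t|$, and $\mathfrak m$ does not depend on the path. Dominated convergence and \eqref{sym} give
$$\lim_Nd_N(y)=\int\E_y\log|D\Phi_{T_0}(x)^{-\top}k|\,d\mathfrak m\ge\gamma_{T_0}(y).\qedhere$$
\end{proof}

\subsection{Low frequencies}

Fix $N$ as in Lemma \ref{high}.

\begin{lemma}\label{rage}
Let $a_n(y)=\big\|\frac1n\sum_{i<n}\E_y[S_{iT_0}^*P_NS_{iT_0}]\big\|$. Then $a_n\to0$ in $L^2(\pi)$.
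\end{lemma}

\begin{proof}
Let $\mathfrak H$ be the space of $\pi$-square-integrable maps from $\cE$ to the Hilbert--Schmidt operators on $\cH$. Define
$$(\mathcal PX)(y)=\E_y\big[S_{T_0}^*X(h_{T_0})S_{T_0}\big].$$
Since $S_{T_0}$ is unitary and $\pi$ is invariant, $\mathcal P$ is a contraction of $\mathfrak H$. By the Markov property and von Neumann's ergodic theorem, the averages in the statement converge in $\mathfrak H$ to some $X$ with $\mathcal PX=X$. We must show that $X=0$.

For the stationary process,
$$\E\|S_{T_0}^*X(h_{T_0})S_{T_0}-X(h_0)\|_{\rm HS}^2=2\|X\|_{\mathfrak H}^2-2\<\mathcal PX,X\>_{\mathfrak H}=0 .$$
Write $S[\mathsf h]$ for the operator $S_{T_0}$ built from a path $\mathsf h\in L^1(0,T_0;\cE)$. The law of $(h_0,h_{T_0})$ is equivalent to $\pi\otimes\pi$. So, for almost every $(y,y')$,
\begin{equation}\label{inter}
X(y')\,S[\mathsf h]=S[\mathsf h]\,X(y)
\end{equation}
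for almost every path $\mathsf h$ of the Ornstein--Uhlenbeck bridge from $y$ to $y'$.

The bridge is Gaussian with Cameron--Martin space $H^1_0(0,T_0;\cE)$, so it has full support in $L^1$. Moreover $S[\mathsf h]$ is strongly continuous in $\mathsf h\in L^1$. Indeed, Duhamel's formula and Lemma \ref{lin} give $\|(S[\mathsf h]-S[\mathsf h'])w\|\le C\|\mathsf h-\mathsf h'\|_{L^1}\|w\|_{H^1}$ on bounded sets of $L^1$. Hence \eqref{inter} holds for all $\mathsf h\in L^1$. Taking $\mathsf h=0$ shows that $X$ is constant almost everywhere. Taking constant paths shows that $X$ commutes with the group generated by $L_{\nabla^\perp y}$, for every $y\in\cE$.

Being constant, $X$ is the limit of the same averages computed for the stationary process. The law of that process is invariant under translations of $\T^2$, and $P_N$ commutes with translations. So $X$ is a Fourier multiplier, with symbol $X_k$, $|k|>1$. By \eqref{matrix}, commutation with all $L_{\nabla^\perp y}$ gives
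$$(X_{k+j}-X_k)\,(j^\perp\cdot k)=0\qquad\text{whenever }|j|=1,\ |k|>1,\ |k+j|>1 .$$
Given $k$, choose a unit lattice vector $j$ with $j^\perp\cdot k\ne0$ and $j\cdot k\ge0$. Then $X_k=X_{k+ij}$ for all $i\in\mathbb N$. Since $\sum|X_k|^2<\infty$, we conclude that $X_k=0$.
\end{proof}

\subsection{Conclusion}

Set $\beta_t(y)=\inf\{\E_y\<\cD_tw,w\>:w\in\cH,\ \|w\|=1\}$. Splitting a unit vector $w$ into $P_Nw$ and $(1-P_N)w$, we get
$$\<d(y)w,w\>\ge d_N(y)-C(1+|y|)\|P_Nw\| .$$
By the definition of $\cD_t$ and the Markov property,
\begin{equation}\label{cocycle}
\E_y\<\cD_{nT_0}w,w\>=\sum_{i<n}\E_y\<d(h_{iT_0})S_{iT_0}w,S_{iT_0}w\> .
\end{equation}
The Cauchy--Schwarz inequality now gives
$$\frac{\beta_{nT_0}(y)}n\ge\frac1n\sum_{i<n}\E_yd_N(h_{iT_0})-C(1+|y|)\,a_n(y)^{1/2}.$$
We integrate against $\pi$. By Lemmas \ref{high} and \ref{rage}, there is a multiple $T_1$ of $T_0$ such that $c:=\int\beta_{T_1}d\pi>0$.

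Applying \eqref{cocycle} with $T_1$ in place of $T_0$, we obtain
$$\beta_{nT_1}(y)\ge\sum_{i<n}\E_y\beta_{T_1}(h_{iT_1}).$$
The function $\beta_{T_1}$ is measurable and $|\beta_{T_1}(y)|\le C(1+|y|)$. The Ornstein--Uhlenbeck process is exponentially ergodic in total variation with weight $1+|y|^2$, so
$$\sum_{i\ge0}\big|\E_y\beta_{T_1}(h_{iT_1})-c\big|\le C(1+|y|^2).$$
Therefore $\beta_{nT_1}(y)\ge cn-C(1+|y|^2)$, which is the assertion of Proposition \ref{main}. \qed

\begin{thebibliography}{99}\small

\bibitem{ACF} A. Agresti, W. Cooperman, P. Flynn, Stability of negative-regularity mixing and applications to stochastic fluids. arXiv:2611.03519.

\bibitem{Bat} G. K. Batchelor, Computation of the energy spectrum in homogeneous two-dimensional turbulence. \emph{Phys. Fluids} 12 (1969), Suppl. II.

\bibitem{BBPS1} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Lagrangian chaos and scalar advection in stochastic fluid mechanics. \emph{J. Eur. Math. Soc.} 24 (2022); arXiv:1809.06484.

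\bibitem{BBPS2} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes. \emph{Probab. Theory Related Fields} 179 (2021).

\bibitem{BBPS3} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number. \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{BFP} J. Bedrossian, P. Flynn, S. Punshon-Smith, Negative regularity mixing for random volume preserving diffeomorphisms. arXiv:2410.19251.

\bibitem{BM} J. Bedrossian, N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math. IH\'ES} 122 (2015).

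\bibitem{Con} P. Constantin, The Littlewood--Paley spectrum in two-dimensional turbulence. \emph{Theor. Comput. Fluid Dyn.} 9 (1997).

\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994).

\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik, A. Zlato\v s, Diffusion and mixing in fluid flow. \emph{Ann. of Math.} 168 (2008).

\bibitem{CR} W. Cooperman, K. Rowan, Fourier mass lower bounds for Batchelor-regime passive scalars. arXiv:2503.05885.

\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Quantitative convergence rates for scaling limit of SPDEs with transport noise. \emph{J. Differential Equations} 394 (2024).

\bibitem{Gal} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).

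\bibitem{Ger} P. G\'erard, Microlocal defect measures. \emph{Comm. Partial Differential Equations} 16 (1991).

\bibitem{GL} D. Guo, X. Luo, Inviscid damping without derivatives near Couette flow. arXiv:2608.24840.

\bibitem{IJ} A. Ionescu, H. Jia, Non-linear inviscid damping near monotonic shear flows. \emph{Acta Math.} 230 (2023).

\bibitem{Kra1} R. H. Kraichnan, Inertial ranges in two-dimensional turbulence. \emph{Phys. Fluids} 10 (1967).

\bibitem{Kra2} R. H. Kraichnan, Inertial-range transfer in two- and three-dimensional turbulence. \emph{J. Fluid Mech.} 47 (1971).

\bibitem{LX} Z. Lin, M. Xu, Metastability of Kolmogorov flows and inviscid damping of shear flows. \emph{Arch. Ration. Mech. Anal.} 231 (2019).

\bibitem{LZ} Z. Lin, C. Zeng, Inviscid dynamical structures near Couette flow. \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{LL} C. Liu, D. Luo, Finite time mixing and enhanced dissipation for 2D Navier--Stokes equations by Ornstein--Uhlenbeck flow. arXiv preprint, July 2023.

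\bibitem{LTZ} D. Luo, B. Tang, G. Zhao, An elementary approach to mixing and dissipation enhancement by transport noise. arXiv:2402.07484.

\bibitem{MB} A. Majda, A. Bertozzi, \emph{Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

\bibitem{Mar} C. Marchioro, An example of absence of turbulence for any Reynolds number. \emph{Comm. Math. Phys.} 105 (1986).

\bibitem{MZ1} N. Masmoudi, W. Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \emph{Ann. of Math.} 199 (2024).

\bibitem{MZ2} N. Masmoudi, W. Zhao, Stability threshold of two-dimensional Couette flow in Sobolev spaces. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 39 (2022).

\bibitem{Mou} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.} 78 (1981).

\bibitem{Pap} U. Pappalettera, Quantitative mixing and dissipation enhancement property of Ornstein--Uhlenbeck flow. \emph{Comm. Partial Differential Equations} 47 (2022).

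\bibitem{Yud} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).

\end{thebibliography}

\end{document}
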